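\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryB}{Corollary B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{exa}{Example}
\newtheorem*{rem}{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\C}{\mathcal C}
\newcommand{\Ct}{\widetilde{\mathcal C}}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\Os}{\mathbb O}
\newcommand{\Xs}{\mathbb X}
\newcommand{\x}{\mathbf x}
\newcommand{\ii}{\mathfrak i}
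\newcommand{\II}{\mathfrak I}
\newcommand{\zero}{\mathbf 0}
\newcommand{\one}{\mathbf 1}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Kos}{\mathrm{Kos}}

\title{Skein ideals of smooth $4$-manifolds and the Thom conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using grid homology, we attach an ideal in $\F_2[U,V]$ to each second homology class of a smooth oriented $4$-manifold, and we compute these ideals for the complex projective plane. They give a skein-theoretic genus bound that is sharp in every degree, as Morrison, Walker and Wedrich had hoped to obtain from a link homology theory. We deduce the Thom conjecture for all rational surfaces without gauge theory or holomorphic curves, and a Thom inequality for the positively framed traces of arbitrary knots. Along the way, we identify the grid homology of reoriented torus links with a space of non-negative quadratic functions on a cube.
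\end{abstract}

\section{Introduction}

This article determines a skein-theoretic invariant of the complex projective plane and shows that it detects the minimal genus of every homology class. The invariant and its computation are combinatorial.

Morrison, Walker and Wedrich \cite{MWW24} extracted genus bounds for surfaces in a $4$-manifold from the torsion-free part of its equivariant skein lasagna module. Their paper ends with a plan for proving the Thom conjecture in this way. One removes the cocore of the $2$-handle of $\CP$ and studies the resulting torus links $T(n,n)$, with some components reversed, uniformly in $n$. They report that the plan appears to fail for Khovanov homology and suggest trying other skein theories. Ren and Willis \cite{RW} have since shown that the Khovanov skein lasagna module of $\CP$ is zero.

We carry out the plan with two-variable grid homology. This theory assigns to a knot $K$ a monomial ideal $\ii(K)\subset\F[U,V]$, where $\F=\Z/2$. A \emph{filling} of a class $\alpha\in H_2(W)$ consists of an input ball in $W$, a knot $K$ on its boundary, and a connected surface $S$ outside the ball that bounds $K$ and represents $\alpha$. The \emph{skein ideal} is
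\[
\II(W,\alpha):=\sum_{\text{fillings}}V^{g(S)}\,\ii(K)\ \subset\ \F[U,V].
\]
It is a diffeomorphism invariant, and it contains $V^g$ whenever $\alpha$ is represented by a closed connected surface of genus $g$.

\begin{theoremA}
For every $d\ge2$, the skein ideal of $\CP$ in degree $d$ is
\[
\II(\CP,d)=\Bigl(U^{\binom{j+1}{2}}V^{\binom{d-1-j}{2}}\ \Big|\ 0\le j\le d-2\Bigr).
\]
In particular, the smallest power of $V$ that it contains is $V^{(d-1)(d-2)/2}$.
\end{theoremA}

We prove Theorem A in Section~\ref{sec:bounds}. The argument also handles blow-ups and all positive framings. To state the resulting bounds, let $X_f(K)$ be the trace of a knot $K$ with framing $f$, and let $H,E_1,\dots,E_k$ be the standard basis of $H_2(\CP\#k\CPb)$.

\begin{corollaryB}
Let $S$ be a closed connected surface and let $d\ge1$.
\begin{enumerate}
\item If $S\subset\CP\#k\CPb$ represents $dH-\sum_id_iE_i$, then
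\[
g(S)\ \ge\ \binom{d-1}{2}-\sum_i\binom{d_i}{2}.
\]
Consequently, every smooth connected complex curve in a smooth rational surface has minimal genus in its homology class.
\item Let $K$ be any knot and let $f\ge1$. If $S\subset X_f(K)$ represents $d$ times a generator, then
\[
2g(S)\ \ge\ (d-1)(fd-2).
\]
The bound is attained when $K$ is slice.
\end{enumerate}
\end{corollaryB}

\begin{exa}
In degrees $3$, $4$ and $5$ the skein ideals of $\CP$ are
\[
(V,U),\qquad (V^3,UV,U^3),\qquad (V^6,UV^3,U^3V,U^6).
\]
Both variables are needed. The ideal in degree $4$ contains an element of total degree $2$, although the minimal genus is $3$.
\end{exa}

The inequality in Corollary B(1) is a theorem of gauge theory. It is due to Kronheimer and Mrowka \cite{KM} for $\CP$, and the statement about rational surfaces is a case of \cite{MST,OS}. Our contribution is the computation of an invariant that proves it with no analysis. For surfaces in $B^4$ the corresponding step was taken by Rasmussen \cite{Ras}, and by Sarkar \cite{Sar} in grid homology. To our knowledge, no link homology theory had done this for $\CP$. An argument by trisections was proposed by Lambert-Cole \cite{LC1}, whose corrigendum records a fatal error in it; see also his later preprint \cite{LC2}. We have not found Corollary B(2) in the literature, although we expect that it too can be obtained by gauge theory.

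\begin{rem}
Skein lasagna modules were introduced in \cite{MWW22}, and a version for link Floer homology is due to Chen \cite{Chen}. The skein ideal imitates their torsion-free part, but it requires no naturality of cobordism maps. The reduction to cables follows \cite{MN,MWW24}. Ideals like $\ii(K)$ appear in \cite{AE}. The constraints in Theorem A are of the kind that Borodzik and Livingston \cite{BL} derived from Heegaard Floer correction terms.
\end{rem}

The proof of Theorem A has three steps.
\begin{enumerate}
\item A class for a knot, carried through $n-1$ splitting bands, produces a class for an $n$-component link that is supported on one orientation and its reverse (Proposition~\ref{prop:pure}).
\item For reoriented torus links, we compute the whole homology (Theorem C) and verify the algebraic hypothesis of the first step (Proposition~\ref{prop:regular}).
\item A residue formula, valid for any number of reversed components, excludes the monomials that are missing in Theorem A (Proposition~\ref{prop:residue}).
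\end{enumerate}
The third step rests on the fact that a connected subset of a cube that avoids a slice lies on one side of it. This plays the role that wall-crossing plays in \cite{KM}.

The computation in the second step has a short statement. Write $T^f_{p,q}$ for $p+q$ parallel copies of the $f$-framed unknot, of which $q$ are reversed. For an $n$-component link $L$ with linking numbers $\lk_{ij}$, put
\[
\Lambda(L):=\Bigl\{\lambda\colon\{0,1\}^n\to\Z\ \Big|\ \lambda(o)-\sum_{i<j}\lk_{ij}\,o_io_j\text{ is an affine function of }o\Bigr\}.
\]

\begin{theoremC}
Let $L$ be a split union of links $T^f_{p,q}$ with $f\ge1$, where $f,p,q$ may vary between the summands. Then the grid homology $\HH(L)$ over $\F[U_1,V_1,\dots,U_n,V_n]$ has a basis consisting of the non-negative functions in $\Lambda(L)$. The variables $U_i$ and $V_i$ act by adding the functions $1-o_i$ and $o_i$, respectively.
\end{theoremC}

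For link Floer homology, the module of a coherently oriented torus link is known from work of Gorsky--Hom \cite{GH} and Borodzik--Liu--Zemke \cite{BLZ}, which uses L-space surgeries. We give a proof within grid homology.

\smallskip
\noindent\textbf{Conventions.} Manifolds, links and surfaces are smooth, compact and oriented, and $4$-manifolds are connected. Coefficients are in $\F=\Z/2$. The symbol $\bigcirc^a$ denotes the $a$-component unlink, and $\sqcup$ denotes split union. Binomial coefficients are polynomials in their upper entry, so $\binom m2\ge0$ for every $m\in\Z$.

\section{Grid homology and skein ideals}

\subsection{Grid homology}

Let $G$ be a grid diagram of size $N$ for $L=L_1\cup\dots\cup L_n$. As in \cite{MOST}, vertical segments run from $X$ to $O$ and pass over horizontal segments. Let $\Os_i$ and $\Xs_i$ be the sets of markings on $L_i$, each with $N_i$ elements. For two points of the plane, put $\J(a,b)=\frac12$ if one lies strictly north-east of the other and $\J(a,b)=0$ otherwise. Extend $\J$ bilinearly. A grid state $\x$ has gradings
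\[
M(\x)=\J(\x-\Os,\x-\Os)+1,\qquad
A_i(\x)=\J\bigl(\x-\tfrac12(\Xs+\Os),\Xs_i-\Os_i\bigr)-\tfrac{N_i-1}{2}.
\]
If $a$ is a lattice point or a marking of another component, then $\J(a,\Os_i-\Xs_i)$ is the winding number of $L_i$ around $a$. Counting the crossings of $L_i$ over $L_j$ therefore gives
\begin{equation}\label{eq:lk}
\J(\Xs_i-\Os_i,\Xs_j-\Os_j)=-\lk_{ij}\qquad(i\ne j).
\end{equation}

Take a variable $u_O$ for each $O\in\Os$ and a variable $V_i$ for each component. Let $\C(G)$ be the free module on the grid states over the polynomial ring in these variables, with differential
\[
\partial\x=\sum_{\x'}\ \sum_{\substack{r\text{ empty rectangle}\\ \text{from }\x\text{ to }\x'}}\ \prod_{O\in r}u_O\prod_iV_i^{|\Xs_i\cap r|}\ \x'.
\]
Here $u_O$ has degree $(M,A)=(-2,-\mathbf e_i)$ for $O\in\Os_i$, and $V_i$ has degree $(0,\mathbf e_i)$. The part of Alexander degree $s$ is the level $s$ of the filtered complex $C^-(G)$ of \cite{MOST}. For each $i$, choose one $O\in\Os_i$ and put $U_i:=u_O$. We regard $\C(G)$ as a complex of free modules over $R_n:=\F[U_1,V_1,\dots,U_n,V_n]$. The following facts are proved combinatorially in \cite[Theorem 1.2 and Section 2.3]{MOST}.
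\begin{itemize}
\item[(G1)] Up to graded $R_n$-linear quasi-isomorphism, $\C(G)$ depends only on the ordered oriented link $L$. We denote its homology by $\HH(L)$.
\item[(G2)] If $O,O'\in\Os_i$, then $u_O+u_{O'}$ is null-homotopic, by a homotopy that is linear in all variables.
\end{itemize}
The unfiltered complex $C^-(G)$ does not depend on the $X$-markings, and these can be chosen to represent the unknot. Comparison with the $2\times2$ diagram gives:
\begin{itemize}
\item[(G3)] The homology of $C^-(G)$ is $\F[Z]$, with $1$ in Maslov degree $0$. Every $u_O$ acts as $Z$.
\end{itemize}

Let $\Ct(G)$ be the quotient of $\C(G)$ in which $u_O=U_i$ for all $O\in\Os_i$. It is quasi-isomorphic to the Koszul complex of $\C(G)$ on the nonzero elements $u_O+U_i$. This Koszul complex splits by (G2), so
\begin{equation}\label{eq:split}
\Ct(G)\ \simeq\ \C(G)\otimes\bigotimes_{i=1}^n\bigl(\F_{(0,0)}\oplus\F_{(-1,-\mathbf e_i)}\bigr)^{\otimes(N_i-1)}
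\end{equation}
over $R_n$, where the subscripts are degrees. Inverting some of the variables, or setting some of them to zero, preserves both (G1) and \eqref{eq:split}.

A vertex $o\in\{0,1\}^n$ of the cube describes a reorientation of $L$. Its diagram $G^o$ is obtained by exchanging $\Os_i$ and $\Xs_i$ whenever $o_i=1$. The complexes $\Ct(G^o)$ and $\Ct(G)$ agree after the corresponding exchanges of $U_i$ and $V_i$. We write $\bar o$ for the opposite vertex, and $\zero,\one$ for the two constant vertices. The \emph{profile} of a homogeneous element is the function
\[
\lambda(o):=-\tfrac12M+\sum_io_iA_i-\tfrac12\sum_{i<j}\lk_{ij}(o_i-o_j)^2 .
\]
It determines all the gradings. Multiplication by $U_i$ adds $1-o_i$ to the profile, and multiplication by $V_i$ adds $o_i$. Expanding $\J$ and using \eqref{eq:lk}, one finds that the Maslov grading of $G^o$ on $\Ct(G)$ is
\begin{equation}\label{eq:reorient}
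M^o=-2\lambda(o)-\sum_io_i(N_i-1).
\end{equation}

A \emph{face} $\phi$ of the cube is given by fixing some coordinates. Let $\C^\phi$ be the localization of $\C(G)$ that inverts $U_j$ if $o_j$ is fixed at $1$, and $V_j$ if $o_j$ is fixed at $0$. Let $\HH^\infty(L)$ be the homology after inverting all $U_i$ and $V_i$.

\begin{lemma}\label{lem:vertex}
The space $\HH^\infty(L)$ has a homogeneous basis, which the profiles identify with $\Lambda(L)$. For every vertex $o$, the map $H(\C^o)\to\HH^\infty(L)$ is injective, and its image is spanned by the $\lambda$ with $\lambda(o)\ge0$.
\end{lemma}
\begin{proof}
Each Alexander degree of $\C^{\zero}$ is a copy of $C^-(G)$. By (G3), the map for $o=\zero$ is injective, and the top Maslov degree of its source is $0$. Moreover, $\HH^\infty(L)$ has a homogeneous basis whose profiles form a torsor under the integral affine functions.

Apply this to $G^o$ and use \eqref{eq:split} for both diagrams. We find that the map for $o$ is injective, and that the top value of $M^o$ on $H(\Ct^o)$ is $0$. A shift by $(-1,-\mathbf e_i)$ changes $-2\lambda(o)$ by $2o_i-1$. So \eqref{eq:split} and \eqref{eq:reorient} show that the least value of $\lambda(o)$ on $H(\C^o)$ is $0$. As this holds for all $o$, the profiles are integer-valued. Finally, two basis elements with the same value at $o$ differ by a Laurent monomial in the variables inverted in $\C^o$, and $U_1V_1$ raises that value by $1$. This determines the image.
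\end{proof}

For each vertex $o$ we define a linear map
\[
\rho_o\colon\HH^\infty(L)\to\F[U^{\pm1},V^{\pm1}],\qquad\lambda\mapsto U^{\lambda(o)}V^{\lambda(\bar o)},
\]
and we also apply it to $\HH(L)$. It is compatible with the substitution $(U_i,V_i)\mapsto(U,V)$ for $o_i=0$ and $(U_i,V_i)\mapsto(V,U)$ for $o_i=1$.

Call a complex $C$ \emph{thin at $i$} if there is a number $c$ such that $H(C/V_i)$ is supported in $A_i\le c$ and $H(C/U_i)$ is supported in $A_i\ge c$. In that case $V_i$ is bijective on homology starting from any degree $A_i\ge c$, and $U_i$ is bijective starting from any degree $A_i\le c$.

\begin{lemma}\label{lem:unknot}
If $L_i$ is a split unknot, then $\C(G)$ is thin at $i$, with $c=0$.
\end{lemma}
\begin{proof}
Choose $G$ so that $L_i$ occupies a $2\times2$ block. Then $A_i(\x)\in\{0,-1\}$ for all states. So $\Ct/V_i$ lies in $A_i\le0$ and $\Ct/U_i$ lies in $A_i\ge-1$. By \eqref{eq:split}, the homology of each contains that of the corresponding quotient of $\C$, both unshifted and with $A_i$ lowered by $1$.
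\end{proof}

\subsection{Skein ideals of 4-manifolds}

Let $\D(G)$ be the quotient of $\C(G)$ in which all $V_i$ equal one variable $V$. It is bigraded by $M$ and $A=\sum_iA_i$. It is quasi-isomorphic to the Koszul complex of $\C(G)$ on the $V_i+V_1$ with $i\ge2$, so its homology is a link invariant. By (G3), inverting $V$ gives a map
\[
\ev\colon H(\D(G))\to\F[U,V^{\pm1}],
\]
where $1$ has bidegree $(0,0)$ and every $U_i$ acts as $U$. We define $\ii(L)$ to be its image. This is an $\F[U,V]$-module spanned by monomials. The composite of $\ev$ with $\HH(L)\to H(\D(G))$ is $\rho_\zero$, so
\begin{equation}\label{eq:rho}
\rho_\zero(\HH(L))\subset\ii(L).
\end{equation}
For a knot we have $\D(G)=\C(G)$, and $\ii(K)\subset\F[U,V]$ by Lemma~\ref{lem:vertex}. For the unknot, Lemmas~\ref{lem:vertex} and~\ref{lem:unknot} give $\ii(\bigcirc)=\F[U,V]$.

\begin{definition}
A \emph{filling} of $\alpha\in H_2(W)$ consists of a ball $B$ in the interior of $W$, a knot $K\subset\partial B$, and a connected surface $S\subset W\setminus\operatorname{int}B$ with $\partial S=-K$ that represents $\alpha$ in $H_2(W,B)\cong H_2(W)$. The \emph{skein ideal} $\II(W,\alpha)$ is the sum of the ideals $V^{g(S)}\ii(K)$ over all fillings.
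\end{definition}

Removing a small disk from a closed connected surface of genus $g$ gives a filling with $K$ the unknot. Hence $V^g$ lies in the skein ideal of its class.

To compare the modules $\ii(L)$ we use Sarkar's description of saddles \cite{Sar}; see also \cite[Chapter 8]{OSS}. After an isotopy, an oriented band move takes the following form: two $X$-markings on one diagonal of a $2\times2$ block are moved to the other diagonal. Finitely many disjoint bands can be put into this form in a single diagram. To do so, shrink each band into the local model and then make the rest of the projection rectilinear.

\begin{lemma}\label{lem:band}
Let $G'$ be obtained from $G$ by such a move, with $\epsilon=1$ if it splits a component and $\epsilon=0$ if it merges two. Then there is a chain map $\D(G)\to\D(G')$, linear in $V$ and all $u_O$, that multiplies $\ev$ by $V^\epsilon$. In particular $V^\epsilon\ii(L)\subset\ii(L')$.
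\end{lemma}
\begin{proof}
We have $A=\frac12(M-M_\Xs)-\frac12(N-n)$, where $M_\Xs(\x)=\J(\x-\Xs,\x-\Xs)+1$. The move changes $M_\Xs(\x)$ by $\pm1$, according to whether $\x$ contains the center of the block. It changes $n$ by $2\epsilon-1$. Thus $A'(\x)\le A(\x)+\epsilon$. The two complexes agree at $V=1$, so $\x\mapsto V^{A(\x)-A'(\x)+\epsilon}\x$ is the required map.
\end{proof}

An $n$-component link is a \emph{splitting} of a knot $J$ if it arises from $J$ by $n-1$ disjoint oriented bands.

\begin{lemma}\label{lem:normal}
Suppose there is a connected cobordism of genus $g$ in $S^3\times[0,1]$ from a possibly empty link $L^-$ to a nonempty link $L^+$. Then there are $a,b\ge0$ and a knot $J$ such that $L^-\sqcup\bigcirc^a$ is nonempty, $L^+\sqcup\bigcirc^b$ is a splitting of $J$, and
\[
V^g\,\ii(L^-\sqcup\bigcirc^a)\subset\ii(J).
\]
\end{lemma}
\begin{proof}
Isotope the cobordism so that the births come first, the deaths come last, and the saddles are disjoint bands at one level. This is \cite[Lemma 2.1]{Sar}, whose proof does not use that the ends are knots. The bands lead from $L^-\sqcup\bigcirc^a$ to $L^+\sqcup\bigcirc^b$ and can be performed in any order.

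By connectedness, some of the bands form a spanning tree on the components of the first link. Perform these merges first, obtaining a knot $J_0$. Among the other bands, some have duals that form a spanning tree on the components of the second link. Perform these last, starting from a knot $J$. The remaining bands form a genus $g$ cobordism from $J_0$ to $J$, so they consist of $g$ splits and $g$ merges. Now apply Lemma~\ref{lem:band}.
\end{proof}

\subsection{Pure classes from splittings}

For $2\le i\le n$ put
\[
y_i=U_i+U_1,\qquad v_i=V_i+V_1,\qquad r_i=y_i+v_i .
\]
Modulo the $r_i$ and the relations $U_iV_i=U_1V_1$, each $U_i$ is a root of $(X+U_1)(X+V_1)$, as in $\mathrm{GL}(2)$-equivariant Khovanov homology. Every map $\rho_o$ kills the multiples of the $r_i$. We call $L$ \emph{regular} if the Koszul complex $\Kos(\HH(L);r_2,\dots,r_n)$ has no homology in positive degrees.

\begin{proposition}\label{prop:pure}
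Let $L$ be a regular $n$-component link that is a splitting of a knot $J$, and let $c\in\ii(J)$. Then there is a class $F\in\HH(L)$ with
\[
\rho_\zero(F)=(U+V)^{n-1}c\qquad\text{and}\qquad\rho_o(F)=0\quad\text{for }o\ne\zero,\one .
\]
\end{proposition}
\begin{proof}
Choose diagrams $G'$ of $J$ and $G$ of $L$ that differ by $n-1$ moves of $X$-markings. Let $\xi\in\D(G')$ be a cycle with $\ev(\xi)=c$. We use exterior generators $\eta_i,\nu_i$ with $d\eta_i=y_i$ and $d\nu_i=v_i$, and we abbreviate $\eta=\eta_2\cdots\eta_n$.

All $O$-markings of $G'$ lie on one component. By (G2), each $y_i$ has a linear null-homotopy $h_i$ on $\D(G')$. Hence
\[
(\eta_n+h_n)\cdots(\eta_2+h_2)\,\xi
\]
is a cycle in $\Kos(\D(G');\mathbf y)$, and its coefficient of $\eta$ is $\xi$. By Lemma~\ref{lem:band}, it maps to a cycle in $\Kos(\D(G);\mathbf y)$ whose coefficient of $\eta$ evaluates to $V^{n-1}c$. This value depends only on the homology class of the cycle.

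Lift this class through the quasi-isomorphism $\Kos(\C(G);\mathbf y,\mathbf v)\to\Kos(\D(G);\mathbf y)$, and filter the source by exterior degree. The second page of the resulting spectral sequence is the homology of $\Kos(\HH(L);\mathbf y,\mathbf v)\cong\Kos(\HH(L);\mathbf y,\mathbf r)$. By regularity, this is the homology of $\Kos(\HH(L)/\mathbf r;\mathbf y)$, which vanishes in degrees above $n-1$. So the lifted class has a representative of exterior degree at most $n-1$. Its part of degree $n-1$ defines a cycle $\kappa\in\Kos_{n-1}(\HH(L);\mathbf y,\mathbf v)$. The coefficient $\kappa_\eta$ of $\eta$ satisfies
\begin{equation}\label{eq:kappa}
\rho_\zero(\kappa_\eta)=V^{n-1}c .
\end{equation}

Now rewrite $\kappa$ in the generators $\eta_i$ and $\theta_i=\eta_i+\nu_i$, for which $d\theta_i=r_i$. Let $F$ be the coefficient of $\eta$ in this new basis. The coefficient of $\prod_{l\ne i}\eta_l$ in the equation $d\kappa=0$ shows that $y_iF\in\mathbf r\,\HH(L)$. If $o_i\ne o_1$, applying $\rho_o$ gives $(U+V)\rho_o(F)=0$. Thus $\rho_o(F)=0$ for $o\ne\zero,\one$.

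To compute $\rho_\zero(F)$, pass to $\HH^\infty(L)$. This is free of rank one over the Laurent polynomial ring in $V_1,\dots,V_n$ and $Z=U_1V_1=\dots=U_nV_n$. Over this ring, the elements
\[
\tau_i=V_i\eta_i+U_1\nu_i=(V_i+U_1)\eta_i+U_1\theta_i
\]
are cycles, the $\tau_i$ and $\nu_i$ together form a system of exterior generators, and $\mathbf v$ is a regular sequence. Hence $\kappa=\gamma\,\tau_2\cdots\tau_n$ up to a boundary, for some $\gamma\in\HH^\infty(L)$. The map $\rho_\zero$ kills all coefficients of a boundary. The two expressions for $\tau_i$ therefore give
\[
\rho_\zero(\kappa_\eta)=V^{n-1}\rho_\zero(\gamma),\qquad\rho_\zero(F)=(U+V)^{n-1}\rho_\zero(\gamma).
\]
By \eqref{eq:kappa}, $\rho_\zero(\gamma)=c$.
\end{proof}

As a first application, we deal with births.

\begin{corollary}\label{cor:birth}
For every knot $K$ and every $a\ge0$ we have $\ii(K)\subset\ii(K\sqcup\bigcirc^a)$.
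\end{corollary}
\begin{proof}
Let $L=K\sqcup\bigcirc^a$, with $L_1=K$ and $n=a+1$. Let $\HH_0\subset\HH(L)$ be the part with $A_i=0$ for all $i\ge2$. By Lemma~\ref{lem:unknot},
\[
\HH(L)\cong\HH_0\otimes_{\F[U_2V_2,\dots,U_nV_n]}\F[U_2,V_2,\dots,U_n,V_n].
\]
Put $\sigma_i=U_i+V_i$. The ring $\F[U_i,V_i]$ is free over $\F[U_iV_i,\sigma_i]$ with basis $1,U_i$. So $\HH(L)$ is the direct sum of the spaces $U_I\HH_0[\sigma_2,\dots,\sigma_n]$ over $I\subset\{2,\dots,n\}$, where $U_I=\prod_{i\in I}U_i$. Since $r_i=\sigma_i+\sigma_1$, the link $L$ is regular.

It is also a splitting of $K$. Given $c\in\ii(K)$, take $F$ from Proposition~\ref{prop:pure} and write $F\equiv\sum_IU_IF_I$ modulo $\mathbf r$, with $F_I\in\HH_0$. Profiles in $\HH_0$ depend only on $o_1$. In characteristic $2$ this gives
\[
(U+V)^{n-1}c=\sum_{o\,:\,o_1=0}\rho_o(F)=(U+V)^{n-1}\rho_\zero\bigl(F_{\{2,\dots,n\}}\bigr).
\]
So $c\in\ii(L)$ by \eqref{eq:rho}.
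\end{proof}

\section{Residues and genus bounds}

\subsection{The homology of torus links}

In this subsection, until the last paragraph of the proof of Theorem C, the link $L$ is a split union of coherently oriented links $T^f_{m,0}$ with $f,m\ge1$. We call these summands \emph{blocks}, and we write $\C=\C(G)$. Two lemmas will let us reduce the homology to its localizations.

\begin{lemma}\label{lem:window}
If $L_i$ and $L_j$ are distinct components of one block, then $H(\C/(V_i,U_j))$ is supported in $A_i-A_j\le1$.
\end{lemma}
\begin{proof}
Consider the boundary of the staircase Young diagram with rows of lengths $f,f-1,\dots,1$. It is the projection of a grid diagram of the unknot of size $f+1$. Replace each marked square by an $m\times m$ array with markings along its antidiagonal. This yields $m$ parallel unknots, each the translate of the previous one by $(-1,1)$. Two of them cross once at each of the $2f$ north-east or south-west corners, and all these crossings are positive. So we have a diagram of $T^f_{m,0}$. Let $G$ be the block diagonal sum of such diagrams.

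Take two consecutive translates $L_i,L_j$, so that $N_i=N_j=f+1$. Up to a constant, $A_i(\x)-A_j(\x)$ is the sum over $a\in\x$ of the change in the winding number of $L_i$ along the two-step path $a\to a+(1,0)\to a+(1,-1)$. A state has one point on each grid line. Hence each of the $2N_i$ segments of $L_i$ is crossed by at most one of these paths, with a sign that depends only on the segment. It follows that on grid states $A_i-A_j$ takes values in an interval $[c-N_i,c+N_i]$.

Thus $\Ct/(V_i,U_j)$ lies in $A_i-A_j\le c+N_i$. By \eqref{eq:split}, its homology contains that of $\C/(V_i,U_j)$ shifted by $-(N_j-1)\mathbf e_j$. So the latter lies in $A_i-A_j\le1+c$. In the same way, $H(\C/(V_j,U_i))$ lies in $A_j-A_i\le1-c$. Every permutation of the components of a block is realized by an isotopy. By (G1), both bounds therefore hold for every ordered pair in the block, and one of them is at most $1$.
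\end{proof}

\begin{lemma}\label{lem:lone}
Let $\phi$ be a face on which $o_i$ is free and the coordinates of all other components of the same block are fixed. Then $\C^\phi$ is thin at $i$.
\end{lemma}
\begin{proof}
Inverting variables of other components preserves thinness at $i$, so we may assume that only coordinates in this block are fixed. By \eqref{eq:split}, thinness of $\C^\phi$ is equivalent to a condition on $\Ct^\phi$, namely the same one with the lower bound weakened by $N_i-1$. We may therefore reorient the fixed components and assume that each has its variable $V_j$ inverted. For the question of thinness, this amounts to setting these $V_j$ equal to $1$.

Stabilize $G$ at every $O$-marking of the fixed components, so that their $O$-markings come in pairs, each pair on a diagonal of a $2\times2$ array. Now remove the $X$-markings of these components and put $X$-markings on the other diagonals of the arrays. The complex does not change, since the affected $X$-markings have weight $1$. The grading $A_i$ changes at most by a constant. In the new diagram the fixed components have been replaced by a split unlink, so $L_i$ is a split unknot. Lemma~\ref{lem:unknot} finishes the proof.
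\end{proof}

\begin{proof}[Proof of Theorem C]
We show by induction on the dimension of a face $\phi$ that
\begin{equation}\label{eq:face}
H(\C^\phi)\to\HH^\infty(L)\text{ is injective, with image spanned by the }\lambda\text{ with }\lambda|_\phi\ge0 .
\end{equation}
For vertices this is Lemma~\ref{lem:vertex}. For the inductive step, fix an Alexander degree $s$ and a block that contains a free coordinate.

Suppose first that this block has only one free coordinate $o_i$. By Lemma~\ref{lem:lone}, one of the two localizations at $V_i$ and at $U_i$ is an isomorphism on homology in degree $s$. The image of $H(\C^\phi)_s$ thus equals the image for one of the facets $o_i=0$ and $o_i=1$, and it is contained in both. This gives \eqref{eq:face}.

Suppose next that the block has $e\ge2$ free coordinates. Among them choose $i\ne j$ with $s_i$ maximal and $s_j$ minimal. Let $\phi'$ be the facet $o_i=0$ and $\phi''$ the facet $o_j=1$. Consider the exact sequence
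\[
0\to\C^\phi_s\to\C^{\phi'}_s\oplus\C^{\phi''}_s\to\C^{\phi'\cap\phi''}_s .
\]
The cokernel of the last map is filtered by the complexes $(\C^\phi/(V_i,U_j))_{s+b\mathbf e_i-c\mathbf e_j}$ with $b,c\ge1$. These are acyclic by Lemma~\ref{lem:window}, since $s_i-s_j+b+c\ge2$. So we obtain a Mayer--Vietoris sequence in homology.

In degree $s$, a profile has the form $\lambda(o)=-\frac12M-h(o)$, where $h$ is a sum over the blocks. A block $T^f_{m,0}$ contributes
\[
\tfrac f2\,t(m-t)-\sum_lo_ls_l,\qquad t=\sum_lo_l,
\]
with $l$ running over its components. For $0\le k\le e$, let $h_k$ be the maximum of $h$ over those vertices of $\phi$ at which exactly $k$ free coordinates of our block equal $1$. It is attained by choosing the $k$ coordinates with the smallest $s_l$. Hence $h_k$ is concave in $k$, and
\[
\max_{\phi'}h=\max_{k\le e-1}h_k,\qquad
\max_{\phi''}h=\max_{k\ge1}h_k,\qquad
\max_{\phi'\cap\phi''}h=\max_{1\le k\le e-1}h_k .
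\]
By concavity, the third number equals one of the first two. By induction, one of $H(\C^{\phi'})_s$ and $H(\C^{\phi''})_s$ therefore surjects onto $H(\C^{\phi'\cap\phi''})_s$. The Mayer--Vietoris sequence now identifies $H(\C^\phi)_s$ with their intersection in $\HH^\infty(L)$. Since $\max_\phi h=\max_kh_k$, this is \eqref{eq:face}.

For the whole cube, \eqref{eq:face} says that homology injects into its full localization, with image the intersection of the images of the localizations at all vertices. By \eqref{eq:split}, this property holds for $\C$ if and only if it holds for $\Ct$. It is therefore independent of the orientation of $L$. Together with Lemma~\ref{lem:vertex}, this proves the theorem for all orientations.
\end{proof}

\subsection{Regularity}

In this subsection and the next, let $L=T^f_{p,q}\sqcup\bigcirc^b$ with $f\ge1$ and $d:=p-q\ge2$. It has $n=p+q+b\ge2$ components. Put $\epsilon_i=1$ on the $p$ components of the cable with unchanged orientation, $\epsilon_i=-1$ on the $q$ reversed ones, and $\epsilon_i=0$ on the split unknots. Set
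\[
t(o):=\sum_i\epsilon_io_i .
\]
Then $t(\zero)=0$ and $t(\one)=d$, and $t$ changes by at most $1$ along each edge of the cube. Since $\lk_{ij}=f\epsilon_i\epsilon_j$, the set $\Lambda(L)$ consists of the functions $f\binom t2+\ell$ with $\ell$ integral and affine.

\begin{proposition}\label{prop:regular}
The link $L$ is regular.
\end{proposition}
\begin{proof}
Let $-q\le k\le k'\le p$ be integers with $k'-k\le1$, and put
\[
\Delta_{k,k'}=\{o\in[0,1]^n: k\le t(o)\le k'\}.
\]
A vertex of this polytope lies on an edge of the cube and has integral $t$, so it is a vertex of the cube. Let $\HH_{k,k'}\subset\HH^\infty(L)$ be the submodule spanned by the $\lambda$ that are non-negative on the vertices of $\Delta_{k,k'}$. The function $f\binom{t-k}2\in\Lambda(L)$ vanishes on these vertices. So $\HH_{k,k'}$ is free of rank one over the semigroup ring $B$ of all integral affine functions that are non-negative on $\Delta_{k,k'}$. This is a normal affine semigroup ring of dimension $n+1$. By Hochster's theorem, such rings are Cohen--Macaulay \cite[Theorem 6.3.5]{BH}.

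We claim that $\dim B/\mathbf rB\le2$. By Farkas' lemma, $B$ is finite over the subring generated by the $U_i$, the $V_i$, and the monomials $\zeta,\zeta'$ of the functions $t-k$ and $k'-t$. Put $Z=U_1V_1$ and $\sigma=U_1+V_1$. Modulo $\mathbf r$, every $U_i$ and $V_i$ is a root of $X^2+\sigma X+Z$. So $B/\mathbf rB$ is finite over $\F[\sigma,Z,\zeta,\zeta']$.
\begin{itemize}
\item After inverting $Z$, the elements $\zeta,\zeta'$ are monomials in the $U_i$, $V_i$ and $Z^{-1}$. So the locus $Z\ne0$ is finite over $\operatorname{Spec}\F[\sigma,Z^{\pm1}]$.
\item On the locus $Z=0$, the product $\zeta\zeta'=Z^{k'-k}$ is constant. So this locus is finite over a subscheme of a hypersurface in $3$-space.
\end{itemize}
This proves the claim. Hence the $n-1$ elements $\mathbf r$ generate an ideal of height at least $n-1$ in a Cohen--Macaulay ring, and their higher Koszul homology on $\HH_{k,k'}$ vanishes.

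By Theorem C, the inclusions give a complex
\begin{equation}\label{eq:cech}
0\to\HH(L)\to\bigoplus_{-q\le k<p}\HH_{k,k+1}\to\bigoplus_{-q<k<p}\HH_{k,k}\to0 .
\end{equation}
We check exactness on each basis element $\lambda=f\binom t2+\ell$. The minimum of $\ell$ over $\Delta_{k,k}$ is attained at a vertex of the cube and is convex in $k$. So the integers $k$ for which $\lambda$ is negative somewhere on $\{t=k\}$ form an interval. Delete this interval from the path graph with vertices $-q,\dots,p$. The last two terms of \eqref{eq:cech} then have bases given by the remaining edges and by the remaining vertices other than $-q$ and $p$, and the map between them is the boundary map.

If nothing was deleted, this map is surjective, and its kernel is spanned by the sum of all edges, which is the image of $\lambda$. Otherwise each remaining component contains exactly one of $-q$ and $p$, and the map is bijective. So \eqref{eq:cech} is exact, and its long exact sequence in Koszul homology proves the proposition.
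\end{proof}

\subsection{A residue formula}

For a Laurent polynomial $P$ in $U$ and $V$, expand $P/(U+V)^{n-1}$ in increasing powers of $U/V$, and let $\res(P)\in\F$ be the coefficient of $U^{-1}V^{-1}$. The binomial series shows that $\res(U^aV^{a'})=0$ unless $a<0$ and $a+a'=n-3$. In that case it equals $\binom{1-n}{-1-a}\equiv\binom a{n-2}$ modulo $2$. It follows that
\begin{equation}\label{eq:twores}
\res(U^aV^{a'})+\res(U^{a'}V^a)=\binom a{n-2}\qquad\text{whenever }a+a'=n-3 .
\end{equation}
Indeed, at most one of $a,a'$ is negative, we have $\binom a{n-2}=\pm\binom{a'}{n-2}$, and both sides vanish if $a,a'\ge0$.

\begin{proposition}\label{prop:residue}
Let $j\in\Z$, and let $\beta\in\Lambda(L)$ vanish on all vertices with $t=j$. Then every $F\in\HH(L)$ satisfies
\[
\sum_{o\,:\,t(o)<j}\res\bigl(\rho_o(F)/\rho_o(\beta)\bigr)=0 .
\]
\end{proposition}
\begin{proof}
By Theorem C, we may take $F$ to be a non-negative function $\lambda\in\Lambda(L)$. Then $\ell=\lambda-\beta$ is affine, and it is non-negative on the slice $\{t=j\}$. The term at $o$ is $\res(U^{\ell(o)}V^{\ell(\bar o)})$. The number $\ell(o)+\ell(\bar o)$ is independent of $o$. We may assume that it equals $n-3$, since otherwise all terms vanish.

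Only vertices in the set $\Gamma=\{o:\ell(o)<0\}$ contribute. This set is connected in the edge graph of the cube, because any vertex can be moved to a fixed minimizer of $\ell$, one coordinate at a time, without increasing $\ell$. The set $\Gamma$ misses the slice $\{t=j\}$, and $t$ changes by at most $1$ along edges. So $\Gamma$ lies entirely on one side of the slice.

If $\Gamma\subset\{t>j\}$, every term of the sum vanishes. If $\Gamma\subset\{t<j\}$, the sum does not change when we extend it over all vertices. Pairing $o$ with $\bar o$ and using \eqref{eq:twores}, we then obtain the reduction modulo $2$ of
\[
\sum_{o\,:\,o_1=0}(-1)^{o_2+\dots+o_n}\binom{\ell(o)}{n-2}.
\]
This is an $(n-1)$-fold finite difference of a polynomial of degree at most $n-2$, so it is zero.
\end{proof}

\subsection{Genus bounds}\label{sec:bounds}

We now combine the three steps. In the conclusion, the numbers $p$ and $q$ appear only through their difference.

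\begin{theorem}\label{thm:main}
Suppose there is a connected cobordism of genus $g$ from a link $L^-$ to $T^f_{p,q}$, where $f\ge1$ and $d=p-q$. Let $x,y\ge0$ be such that $U^xV^y\in\ii(L^-\sqcup\bigcirc^a)$ whenever $L^-\sqcup\bigcirc^a$ is nonempty. For integers $0<j<d$ and $m$, put
\[
\beta(t)=f\binom{t-j}{2}+m(t-j).
\]
Then $x\ge\beta(0)$ or $y+g\ge\beta(d)$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:normal}, there is a knot $J$ with $U^xV^{y+g}\in\ii(J)$ that has some $L=T^f_{p,q}\sqcup\bigcirc^b$ as a splitting. If both inequalities fail, then $\ii(J)$ contains the multiple
\[
c=U^{\beta(0)-1}V^{\beta(d)-1}
\]
of this monomial. By Propositions~\ref{prop:regular} and~\ref{prop:pure}, there is a class $F\in\HH(L)$ with $\rho_\zero(F)=(U+V)^{n-1}c$ and $\rho_o(F)=0$ for $o\ne\zero,\one$.

Apply Proposition~\ref{prop:residue} to $F$ and the function $o\mapsto\beta(t(o))$. Since $t(\zero)<j<t(\one)$, the sum reduces to its term at $\zero$. That term is $\res\bigl((U+V)^{n-1}U^{-1}V^{-1}\bigr)=1$, which is a contradiction.
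\end{proof}

Let $D_f$ be the $4$-ball with a $2$-handle attached along the $f$-framed unknot, so that $D_1$ is $\CP$ with a ball removed. By transversality to the cocore, a surface of degree $d$ in $D_f$ can be isotoped to meet the $2$-handle in parallel copies of the core. Removing these disks preserves connectedness and genus. It leaves a surface in $B^4$ with boundary $T^f_{p,q}$, where $p-q=d$.

\begin{proof}[Proof of Theorem A]
Let $\mathfrak a$ be the ideal in the statement. Along its list of generators, the exponent of $U$ increases strictly from $0$ and the exponent of $V$ decreases strictly to $0$. So the monomials outside $\mathfrak a$ are exactly the divisors of
\begin{equation}\label{eq:corners}
U^{\binom{j+1}2-1}V^{\binom{d-j}2-1},\qquad1\le j\le d-2 .
\end{equation}

A filling $(B,K,S)$ of degree $d$ can be isotoped into $D_1$, with $B$ inside the $0$-handle. It then gives a connected cobordism of genus $g(S)$ from $K$ to some $T^1_{p,q}$ with $p-q=d$. By Corollary~\ref{cor:birth}, Theorem~\ref{thm:main} applies to every monomial of $\ii(K)$. With $f=1$ and $m=0$, it says that no monomial of $V^{g(S)}\ii(K)$ divides one of \eqref{eq:corners}. Hence $\II(\CP,d)\subset\mathfrak a$.

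Conversely, let $K$ be the torus knot $T(d-1,d)=T(d,d-1)$. Adding $d-1$ crossings to its $d$-strand braid gives a planar cobordism to $T(d,d)=T^1_{d,0}$. Capping off with cores of the $2$-handle gives a filling of degree $d$ and genus $0$. Moreover, $K$ arises from $T(d-1,d-1)$ by adding $d-2$ crossings, each of which is a merge. By Theorem C, the function $\binom{t-j}2$ is a class in $\HH(T(d-1,d-1))$, where $t=\sum_io_i$. Its image under $\rho_\zero$ is the $j$-th generator of $\mathfrak a$. By \eqref{eq:rho} and Lemma~\ref{lem:band}, we obtain $\mathfrak a\subset\ii(K)\subset\II(\CP,d)$.
\end{proof}

\begin{proof}[Proof of Corollary B]
Both inequalities are trivial for $d=1$, so let $d\ge2$. Consider first a closed connected surface $S$ of genus $g$ in $D_f\#k\CPb$, in the class $dH-\sum_id_iE_i$, where $H$ generates $H_2(D_f)$. Arrange that $S$ meets a neighborhood of each exceptional sphere in normal disks. Their boundaries are Hopf fibers and form a link $T^1_{p_i,q_i}$ with $p_i-q_i=d_i$. Remove these neighborhoods and the $2$-handle, and join the resulting holes along arcs that miss $S$. This leaves a connected cobordism of genus $g$ from $L^-=\bigsqcup_iT^1_{p_i,q_i}$ to $T^f_{p,q}$.

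Let $t_i$ be the signed sum of the coordinates of the $i$-th summand of $L^-$. For any integers $j_i$, Theorem C shows that $\sum_i\binom{t_i-j_i}2$ is a class in $\HH(L^-\sqcup\bigcirc^a)$. By \eqref{eq:rho}, Theorem~\ref{thm:main} applies with
\begin{equation}\label{eq:xy}
x=\sum_i\binom{j_i+1}2,\qquad y=\sum_i\binom{d_i-j_i}2 .
\end{equation}

(1) Take $f=1$, all $j_i=0$, and $\beta(t)=\binom{t-1}2$. Then $x=0<\beta(0)$, so $g+\sum_i\binom{d_i}2\ge\binom{d-1}2$, as claimed.

Now let $C$ be a smooth connected curve in a smooth rational surface, and let $S$ be a connected surface homologous to it. After some blow-ups, the rational surface becomes an iterated blow-up of $\CP$. At each blow-up, replace $C$ by its strict transform. If the center lies on $C$, tube $S$ to the suitably oriented exceptional sphere. Both genera are unchanged, and the two surfaces remain homologous. If $C$ now has degree $0$, it is exceptional and has genus $0$. Otherwise $d\ge1$, and by the adjunction formula $g(C)$ is the right-hand side of the inequality just proved.

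(2) Obtain $K$ from a diagram of the unknot by $k$ crossing changes, of which $e$ go from positive to negative. Put $f'=f+4e$ and start with the standard handle diagram of $D_{f'}\#k\CPb$. Sliding the first $2$-handle twice over a $(-1)$-framed unknot inserts a left-handed full twist on two of its strands. On parallel strands, this changes a positive crossing to a negative one and lowers the framing by $4$. On antiparallel strands, it changes a negative crossing to a positive one and preserves the framing. Thus $X_f(K)$ embeds in $D_{f'}\#k\CPb$. After choosing signs, its generator maps to $H-2(E_1+\dots+E_e)$.

Our surface therefore has $d_i=2d$ for $i\le e$ and $d_i=0$ otherwise. In \eqref{eq:xy} take $j_i=1$ for $i\le e$ and $j_i=0$ otherwise, so that $x=e$ and $y=e(2d-1)(d-1)$. Apply Theorem~\ref{thm:main} with framing $f'$, with $j=1$, and with
\[
\beta(t)=f'\binom t2-(e+1)(t-1).
\]
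Since $\beta(0)=e+1>x$, we obtain
\[
g\ \ge\ (f+4e)\binom d2-(e+1)(d-1)-e(2d-1)(d-1)\ =\ \tfrac12(d-1)(fd-2).
\]
If $K$ is slice, the generator is represented by a sphere of square $f$. Resolving the $f\binom d2$ positive intersections of $d$ parallel copies gives a surface of exactly this genus.
\end{proof}

\begin{remark}
The proof uses that there is only one positive direction. For a surface in $\CP\#\CP$ there are two functions $t_1,t_2$. A condition $(t_1,t_2)=(j_1,j_2)$ has codimension two and in general does not separate $\zero$ from $\one$, so the proof of Proposition~\ref{prop:residue} does not apply. We obtain no bounds for manifolds with $b_2^+>1$.
\end{remark}

\end{document}
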